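\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,mathtools,amsthm}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sh}{\mathrm{Sh}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\title{Closed hyperbolic $3$-manifold groups do not embed in $\mathrm{SL}(3,\mathbb{Z})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that no discrete subgroup of $\SL(3,\R)$, and in particular no subgroup of $\SL(3,\Z)$, is isomorphic to the fundamental group of a closed hyperbolic $3$-manifold. This settles the closed case of a question of Labourie, Long and Reid. More generally, the real cohomology of a Gromov hyperbolic discrete subgroup of $\SL(3,\R)$ vanishes above degree two.
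\end{abstract}
\maketitle

\section{Introduction}

A finitely generated subgroup of $\SL(n,\Z)$ is \emph{thin} if it is Zariski-dense and has infinite index \cite{Sar14}. A basic problem is to decide which groups occur in this way for a given $n$. Closed surface groups occur for $n=3$, even in infinite families of fixed genus \cite{LRT11}. Closed hyperbolic $3$-manifold groups occur for every $n\geq4$ \cite{CC15,ADLM25}, and D.~H.~Lee \cite{Lee26} recently found one such group with infinitely many thin embeddings in $\SL(4,\Z)$ whose images are pairwise noncommensurable up to conjugacy.

This leaves $n=3$. Long and Reid \cite{LR11} asked whether $\SL(3,\Z)$ contains the fundamental group of a hyperbolic $3$-manifold of finite volume. They also asked the corresponding question for discrete subgroups of $\SL(3,\R)$, which they attribute to Labourie; see \cite{ADLM25,CMW25} for recent discussions. We answer both questions for closed manifolds.

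\begin{thm}\label{1.1}
Let $M$ be a closed hyperbolic $3$-manifold or, more generally, a closed negatively curved manifold of dimension at least $3$. Then $\pi_1(M)$ has no discrete and faithful representation into $\SL(3,\R)$. In particular, $\SL(n,\Z)$ contains a closed hyperbolic $3$-manifold group if and only if $n\geq4$.
\end{thm}

The obstruction is cohomological, and it applies to all hyperbolic groups.

\begin{thm}\label{1.2}
Let $\Gamma$ be a discrete subgroup of $\SL(3,\R)$ which is Gromov hyperbolic. Then $H^k(\Gamma;\R)=0$ for every $k\geq3$.
\end{thm}

Surface groups show that the degree cannot be lowered. Hyperbolicity is needed, since $\SL(3,\Z)$ contains the groups of closed Nil and Sol manifolds. Discreteness is needed too, since some cocompact arithmetic Kleinian groups embed in $\SO(3)$ by Galois conjugation.

Two approaches to such statements were available. The first uses boundary maps. With these, Canary and Tsouvalas \cite{CT20} proved that an Anosov subgroup of $\SL(3,\R)$ is virtually a free group or a surface group, which gives Theorem~\ref{1.2} for Anosov subgroups. A general discrete subgroup may be distorted, its singular values need not separate, and it comes with no continuous boundary map; see \cite{DT23,DH24} for the difficulties this causes. The second approach, due to Kapovich \cite{Kap09} in rank one, bounds the homological dimension by the critical exponent. Connell, McReynolds and Wang \cite{CMW25} developed it in higher rank. Their bounds do not reach degree three for $\SL(3,\R)$, and they point out that a positive answer to their Question~1(A) would rule out closed hyperbolic $3$-manifold groups.

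Our proof is also based on growth, but it needs more than property $(T)$ provides. A lattice in $\SL(3,\R)$ has about $T^6$ elements of operator norm at most $T$. For a discrete subgroup of infinite covolume, the decay of matrix coefficients \cite{Oh02} lowers the exponent to $9/2$. The exponent that governs cohomology in degree three turns out to be $3$.

\begin{thm}\label{1.3}
Let $\Gamma$ be a torsion-free, Zariski-dense, discrete subgroup of $\SL(3,\R)$ which is Gromov hyperbolic, and let $|\cdot|$ be a word length on $\Gamma$. Then
\[\sup_{n\geq0}\ \sum_{|\gamma|=n}\|\gamma\|^{-3}<\infty.\]
\end{thm}

Theorem~\ref{1.3} is proved in Section~\ref{sec:growth} by self-improvement. If $\Gamma$ grew faster, an entropy inequality would force the images of a subset of $\RP^2$ under different words to overlap. Each overlap produces an element whose two largest singular values are close, and hyperbolicity ensures that different overlaps produce essentially different elements. One obtains more such elements than their own growth rate allows.

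To deduce Theorem~\ref{1.2}, we represent a $3$-cycle by a closed $2$-form on the $5$-dimensional symmetric space and integrate this form over maximal flats, as in the theory of modular symbols \cite{AR79}. Theorem~\ref{1.3} is just enough to give the form a finite flux at infinity. The flux is odd under the antipodal map of $S^2$, and an ergodicity theorem (Section~\ref{sec:erg}) shows that it is zero. The integrals over almost all flats then vanish (Section~\ref{sec:flux}), and this yields an invariant primitive (Section~\ref{sec:van}).

We do not settle the case of manifolds with cusps. Their groups contain $\Z^2*\Z$, so an embedding of one in $\SL(3,\Z)$ would also answer an open question of Kapovich \cite[Question~1.1]{DT23}. Note also that Theorem~\ref{1.2} concerns trivial real coefficients; we do not claim that $\mathrm{vcd}(\Gamma)\leq2$.

\section{Preliminaries}

\subsection{The symmetric space}
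Put $G=\SL(3,\R)$. For $g\in G$ choose a decomposition $g=k_g\,\mathrm{diag}(\sigma_1,\sigma_2,\sigma_3)\,l_g$ with $k_g,l_g\in\SO(3)$ and $\sigma_1\geq\sigma_2\geq\sigma_3>0$. Set
\[s(g)=\log\frac{\sigma_1}{\sigma_2},\qquad t(g)=\log\frac{\sigma_2}{\sigma_3},\qquad w(g)=\|g^{-1}\|^{-3},\qquad \alpha_g=k_ge_3.\]
Then $s(g^{-1})=t(g)$, $w(gg')\geq w(g)w(g')$, and
\begin{equation}\label{norms}
3\log\|g\|=2s(g)+t(g),\qquad 3\log\|g^{-1}\|=s(g)+2t(g).
\end{equation}
In the coordinates $(s,t)$, Haar measure has density $O(e^{2(s+t)})$.

We let $G$ act linearly on $\RP^2$, whose points we represent by unit vectors. We regard $\alpha\in S^2$ as the normal vector of the oriented plane $\alpha^\perp$, so that $G$ acts on $S^2$ by $g\cdot\alpha=g^{-T}\alpha/|g^{-T}\alpha|$. The Jacobian of this map is
\[J_g(\alpha)=|g^{-T}\alpha|^{-3}\geq w(g).\]

Let $\mathcal P$ be the cone of positive definite symmetric matrices, with the action $g\cdot y=gyg^T$. The symmetric space is $X=\mathcal P/\R_{>0}$, with base point $o=[I]$. It is the interior of the compact convex set $D$ of positive semidefinite matrices of trace one, on which $G$ acts projectively. We use the same notation for a subset of $\mathcal P$ and its image in $X$, and for a form on $X$ and its pullback to $\mathcal P$.

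For $\alpha\in S^2$, let $C_\alpha$ be the cone of positive semidefinite matrices with image in $\alpha^\perp$. It has dimension $3$, and its relative boundary is $\partial C_\alpha=\{vv^T:v\in\alpha^\perp\}$. A linear map of a plane with determinant $\delta$ acts on its symmetric square with determinant $\delta^3$. Hence the orientation of $\alpha^\perp$ orients $C_\alpha$. The map $g:C_\alpha\to C_{g\cdot\alpha}$ preserves these orientations, and $C_{-\alpha}$ is $C_\alpha$ with the opposite orientation. For $x\in\mathcal P$ and unit vectors $z\neq\pm z'$, put
\[\Delta_x(z,z')=\{x+\tau zz^T+\tau'z'z'^T:\tau,\tau'\geq0\},\]
oriented by $(\tau,\tau')$. The sets $x+C_\alpha$ and $\Delta_x(z,z')$ embed properly in $X$.

\begin{lemma}\label{geometry}
Let $\mathcal K\subset\mathcal P$ be compact and let $R>0$. There is a constant $C$ such that the following hold for every $g\in G$ and $B=B(go,R)\subset X$.
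\begin{enumerate}
\item The set of $\alpha$ such that $x+C_\alpha$ meets $B$ for some $x\in\mathcal K$ has area at most $Cw(g)$, and lies within distance $Ce^{-t(g)}$ of $\{\pm\alpha_g\}$.
\item If $x+\partial C_\alpha$ meets $B$ for some $x\in\mathcal K$ and some $\alpha$, then $t(g)\leq C$.
\item The set of $(z,z')$ such that $\Delta_x(z,z')$ meets $B$ for some $x\in\mathcal K$ has measure at most $Ce^{-2s(g)-2t(g)}$.
\item If $Y\subset D$ is convex of dimension $j$, then the Riemannian $j$-volume of $Y\cap B$ and $(j-1)$-volume of $\partial Y\cap B$ are at most $C$.
\item The inclusion $B\to D$ is $Ce^{-s(g)}$-Lipschitz for the Euclidean metric on $D$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $s=s(g)$ and $t=t(g)$. Suppose that $y\in x+C_\alpha$ projects into $B$. Since $y\geq x$ and $\alpha^Ty\alpha=\alpha^Tx\alpha$, the least eigenvalue of $y$ is comparable to $1$. Therefore
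\begin{equation}\label{compare}
y\asymp\sigma_3^{-2}gg^T=k_g\,\mathrm{diag}(e^{2s+2t},e^{2t},1)\,k_g^T
\end{equation}
as quadratic forms. Evaluating at $\alpha$ gives $|\langle\alpha,k_ge_1\rangle|=O(e^{-s-t})$ and $|\langle\alpha,k_ge_2\rangle|=O(e^{-t})$. This proves (1), as $w(g)=e^{-s-2t}$. If $y-x$ has rank at most one, then $y$ agrees with $x$ on a plane, so its middle eigenvalue is bounded. This proves (2).

For (3), let $y=x+\tau zz^T+\tau'z'z'^T$, and assume by symmetry that $\tau\geq\tau'$. By \eqref{compare} we have $1+\tau\asymp e^{2s+2t}$. Also $(1+\tau)zz^T$ is at most a constant multiple of $y$. Hence $|\langle z,k_ge_2\rangle|=O(e^{-s})$ and $|\langle z,k_ge_3\rangle|=O(e^{-s-t})$, which confines $z$ to a set of area $O(e^{-2s-t})$. For fixed $z$ and uniform $z'$, the unit normal of the plane they span is uniform on a great circle. By (1), this confines $z'$ to a set of area $O(e^{-t})$.

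For (4), apply $g^{-1}$, which preserves convexity and volume. On $B(o,R)$ the Riemannian and Euclidean metrics are comparable, and the Euclidean volumes of a convex subset of $D$ and of its boundary are bounded. For (5), note that $(P,y)\mapsto PyP^T/\tr(PyP^T)$ is smooth for $P\neq0$ and $y\in\mathcal P$. It is constant in $y$ when $P$ has rank one, and $g/\|g\|$ is within $e^{-s}$ of such a matrix of norm one.
\end{proof}

\subsection{Hyperbolic groups}
From here until the proof of Theorem~\ref{1.2}, the group $\Gamma$ is as in Theorem~\ref{1.3}. Write $(\cdot\mid\cdot)$ for the Gromov product based at $1$, and fix a metric $d_\infty$ on the compact space $\overline\Gamma=\Gamma\cup\partial\Gamma$. The \emph{shadow} $\Sh_R(\gamma)\subset\partial\Gamma$ consists of the endpoints of the geodesic rays from $1$ that pass within distance $R$ of $\gamma$. We use the following standard properties.

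\begin{fact}[\cite{GH90,BH99}]\label{hyp}\
\begin{enumerate}
\item The stabilizer of a point of $\partial\Gamma$ is cyclic. A nontrivial virtually solvable subgroup of $\Gamma$ lies in a unique maximal cyclic subgroup, and the latter is its own normalizer.
\item For every $B$ there is $C$ such that, if $|a_i|\geq C$ and $(a_i^{-1}\mid a_{i+1})\leq B$ for all $i$, then every geodesic from $1$ to $a_1\cdots a_k$ passes within $C$ of $a_1$.
\item Fix $R$. The shadows $\Sh_R(\gamma)$ with $|\gamma|=n$ have multiplicity bounded independently of $n$. The diameter of $\Sh_R(\gamma)\cup\{\gamma\}$ tends to $0$ as $|\gamma|\to\infty$.
\item For every $r>0$ there is $R$ such that $\gamma\xi\in\Sh_R(\gamma)$ whenever $\xi\in\partial\Gamma$ and $d_\infty(\xi,\gamma^{-1})\geq r$.
\item For every $R$ there is $R'$ such that, for each $\gamma\in\Gamma$, we have $\gamma^{-1}\Sh_R(\gamma g)\subset\Sh_{R'}(g)$ for all but finitely many $g\in\Gamma$.
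\end{enumerate}
\end{fact}

\subsection{Zariski-dense discrete groups}
For $\xi,\eta\in\partial\Gamma$, the set $\{\gamma:\gamma\xi=\eta\}$ is empty or a coset of a cyclic group, so it is not Zariski-dense. Since $G$ is an irreducible variety, we obtain the first statement below.

\begin{fact}\label{generic}\
\begin{enumerate}
\item The group $\Gamma$ is not covered by finitely many sets, each of which is a proper algebraic subset of $G$ or has the form $\{\gamma:\gamma\xi=\eta\}$.
\item \cite{Pra94} The group $\Gamma$ contains an element whose eigenvalues are real and have distinct absolute values.
\end{enumerate}
\end{fact}

Lattices of $G$ contain $\Z^2$ \cite{PR72}, so $\Gamma$ has infinite covolume. Thus the following applies to $L^2(\Gamma\backslash G)$.

\begin{fact}[\cite{Oh02}]\label{decay}
There is $C$ such that, for every unitary representation $\pi$ of $G$ without nonzero invariant vectors and all $\SO(3)$-invariant unit vectors $v,v'$, we have $|\langle\pi(g)v,v'\rangle|\leq Ce^{-(s(g)+t(g))/4}$.
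\end{fact}

Put $\phi(g)=e^{-2s(g)-2t(g)}=\|g\|^{-2}\|g^{-1}\|^{-2}$, and define a function on $\Gamma\backslash X$ by
\[\Phi(go)=\sum_{\gamma\in\Gamma}\phi(\gamma g).\]

\begin{lemma}\label{green}
The function $\Phi$ is finite. For every $c>0$, the set of points of $\Gamma\backslash X$ at which both $\Phi$ and the injectivity radius are at least $c$ is relatively compact.
\end{lemma}
\begin{proof}
Let $f_0\in C_c(G)$ be nonzero, nonnegative and right $\SO(3)$-invariant, and put $f(g)=\sum_\gamma f_0(\gamma g)$. Multiplying $g$ on either side by a bounded element changes $\phi(g)$ by a bounded factor. Hence $\Phi(go)\asymp\int_Gf(gh)\phi(h)\,dh$, and $\Phi$ varies by a bounded factor on unit balls. The function $\phi\,e^{-(s+t)/4}$ is integrable on $G$. Pairing $\Phi$ with nonnegative functions in $L^2(\Gamma\backslash X)$ and using Fact~\ref{decay}, we see that $\Phi\in L^2(\Gamma\backslash X)$. So $\Phi$ is finite everywhere. If the set in the statement were unbounded, there would be infinitely many disjoint embedded balls of a fixed radius on which $\Phi$ is bounded below, which is impossible.
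\end{proof}

\section{Growth}\label{sec:growth}

In this section we prove Theorem~\ref{1.3}. We use a variant of Quint's growth indicator \cite{Qui02} which keeps track of word length.

\begin{definition}
A triple $(p,q,h)$ with $p,q\geq0$ is \emph{attainable} if for every $\varepsilon>0$ there are $L\geq1/\varepsilon$ and a set $E\subset\Gamma$ of elements of equal word length such that
\[\#E\geq e^{(h-\varepsilon)L},\qquad |s(\gamma)-pL|\leq\varepsilon L,\qquad |t(\gamma)-qL|\leq\varepsilon L\qquad(\gamma\in E).\]
\end{definition}

The set of attainable triples is closed. It is preserved by positive scaling, by decreasing $h$, and by exchanging $p$ and $q$. Discreteness and the bound on Haar measure give
\begin{equation}\label{volume}
h\leq2(p+q).
\end{equation}
Our aim is to improve this to $h\leq2p+q$.

\subsection{Alphabets}
We first build semigroups in which norms almost multiply, in the spirit of \cite{AMS95,Qui02}. Let $E_j$ be a nonempty set of elements of word length $\ell_j\to\infty$. We say that $(E_j)$ \emph{converges} to $(P,Q,\xi^+,\xi^-)$ if
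\[\big(\gamma/\|\gamma\|,\ \gamma^{-1}/\|\gamma^{-1}\|,\ \gamma,\ \gamma^{-1}\big)\longrightarrow(P,Q,\xi^+,\xi^-)\]
uniformly for $\gamma\in E_j$, the last two limits being taken in $\overline\Gamma$. These quadruples lie in a compact metric space. Hence, given any $M_j\to\infty$, we can split $E_j$ into at most $M_j$ parts so that every choice of one part for each $j$ has a convergent subsequence.

Call a finite set $S\subset\Gamma$ an \emph{alphabet} if it has the following two properties, where words are positive words in $S$.
\begin{enumerate}[(a)]
\item Distinct words of the same length represent distinct elements.
\item There is $C_S$ such that, for all $m,n\geq1$, each element of $\Gamma$ has at most $C_S(m+n)$ expressions $\gamma'^{-1}\gamma$ in which $\gamma'$ and $\gamma$ are words of lengths $m$ and $n$ with different first letters.
\end{enumerate}

\begin{lemma}\label{alphabet}
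Suppose that $(E_j)$ converges and that $f\in\Gamma$ satisfies $f\xi^+\neq\xi^-$. For large $j$, the set $E_jf$ is a union of a bounded number of alphabets.
\end{lemma}
\begin{proof}
The elements of $E_jf$ tend to $\xi^+$ and their inverses tend to $f^{-1}\xi^-\neq\xi^+$. So $(a^{-1}\mid a')$ is bounded for $a,a'\in E_jf$, independently of $j$. By Fact~\ref{hyp}(2), there is $C$ such that, for large $j$, a geodesic from $1$ to any nonempty word passes within $C$ of its first letter. Put $\ell=\ell_j-|f|-C$. Such a geodesic has length at least $\ell$, and its point at distance $\ell$ from $1$ lies within $3C+2|f|$ of the first letter. By thinness of triangles there is $R$, independent of $j$, such that two words $\gamma,\gamma'$ whose first letters are more than $R$ apart satisfy $(\gamma\mid\gamma')<\ell$.

Split $E_jf$ into boundedly many sets whose elements are more than $R$ apart, and let $S$ be one of them. Words $\gamma,\gamma'$ in $S$ with different first letters satisfy $(\gamma\mid\gamma')<\ell\leq|\gamma|$, so $\gamma\neq\gamma'$. Cancelling a common prefix gives (a). The same inequality shows that $\gamma'^{-1}$ lies within $\ell+O(1)$ of any fixed geodesic from $1$ to $\gamma'^{-1}\gamma$. That geodesic has length $O_S(m+n)$, which gives (b).
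\end{proof}

\begin{lemma}\label{schottky}
Let $(p,q,h)$ be attainable with $p+q>0$, and let $\varepsilon>0$. There are $L\geq1/\varepsilon$, an alphabet $S$ with $\#S\geq e^{(h-\varepsilon)L}$, and a nonempty compact set $U\subset\RP^2$ with $SU\subset U$, such that every word $\gamma$ of length $k$ satisfies
\[|s(\gamma)-pkL|\leq\varepsilon kL,\qquad|t(\gamma)-qkL|\leq\varepsilon kL,\qquad|\gamma z|\geq e^{-\varepsilon kL}\|\gamma\|\quad(z\in U).\]
\end{lemma}
\begin{proof}
Take $E_j$ and $L_j$ from the definition, with errors tending to zero. At the cost of a factor $e^{o(L_j)}$ in cardinality, we may assume that $(E_j)$ converges. By Fact~\ref{generic}(1), there is $f\in\Gamma$ with $\tr(Pf)\neq0$, $\tr(f^{-1}Q)\neq0$ and $f\xi^+\neq\xi^-$.

Write $\R^3=V_1\oplus V_0$, where $Pf$ is invertible on $V_1\neq0$ and nilpotent on $V_0$. Choose norms on the summands and $c>0$ so that $Pf$ multiplies norms by at least $4c$ on $V_1$ and by at most $c$ on $V_0$. Every matrix close to $Pf$ preserves the cone $\{v_1+v_0:|v_0|\leq|v_1|\}$ and is uniformly bounded below on it. Let $U$ be the projectivization of this cone. We obtain $c'>0$ such that, for large $j$ and $a_1,\dots,a_k\in E_jf$,
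\[c'^k\prod_i\|a_i\|\leq|a_1\cdots a_kz|\leq\|a_1\cdots a_k\|\leq\prod_i\|a_i\|\qquad(z\in U).\]
The same argument with $f^{-1}Q$ gives $\log\|(a_1\cdots a_k)^{-1}\|=\sum_i\log\|a_i^{-1}\|+O(k)$. In view of \eqref{norms}, we can take $L=L_j$ for large $j$, and let $S$ be the largest alphabet provided by Lemma~\ref{alphabet}.
\end{proof}

\begin{lemma}\label{sum}
If $(p,q,h)$ and $(p',q',h')$ are attainable, with $p+q>0$ and $p'+q'>0$, then so is their sum.
\end{lemma}
\begin{proof}
The words of length $k$ in Lemma~\ref{schottky} have only $O_S(k)$ different word lengths in $\Gamma$. It follows that, for each $\varepsilon$, the sets in the definition of attainability exist for all large $L$. We may therefore choose convergent sequences $(E_j)$ and $(E_j')$ for the two triples with the same scales $L_j$. Choose $f\in\Gamma$ with $PfP'\neq0$, $Q'f^{-1}Q\neq0$ and $f\xi'^+\neq\xi^-$. For $\gamma\in E_j$, $\gamma'\in E_j'$ and large $j$, we have $\|\gamma f\gamma'\|\asymp\|\gamma\|\|\gamma'\|$, and likewise for the inverses. Moreover $(\gamma^{-1}\mid f\gamma')$ is bounded. Thus $\gamma$ is a bounded distance from the point at distance $\ell_j$ along a geodesic from $1$ to $\gamma f\gamma'$. So the map $(\gamma,\gamma')\mapsto\gamma f\gamma'$ has fibers of bounded size, and its values have boundedly many word lengths.
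\end{proof}

\subsection{Overlaps}
The next lemma is a case of Ledrappier's inequality between Furstenberg entropy and Lyapunov exponents \cite{Led84,LL21}. We include a proof, which follows the usual proof of Ruelle's inequality. We write $H$ for Shannon entropy.

\begin{lemma}\label{entropy}
There is a universal constant $C_0$ with the following property. Let $a$ be uniformly distributed in a finite set $S\subset G$, and let $y$ be an independent random point of $\RP^2$. If $x=ay$ has the same law as $y$, then
\[H(a\mid x)\geq\log\#S-3\max_{g\in S}\log\|g\|-C_0.\]
\end{lemma}
\begin{proof}
Let $\mathcal Q$ be a partition of $\RP^2$ into cells of diameter at most $r$ and area comparable to $r^2$. Since $H(\mathcal Q(x))=H(\mathcal Q(y))=H(\mathcal Q(y)\mid a)$, we have
\[\log\#S-H(a\mid\mathcal Q(x))=H(\mathcal Q(y)\mid a)-H(\mathcal Q(x)\mid a)\leq H(\mathcal Q(y)\mid a,\mathcal Q(x)).\]
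The derivative of $g\in S$ at $z\in\RP^2$ is $A/c$, where $c=|gz|$ and $A:\R^3/z\to\R^3/gz$ is the induced map. If $b_1,b_2$ are the singular values of $A$, then $cb_1b_2=1$ and $c,b_1,b_2\leq\|g\|$. For small $r$, a comparison of areas shows that the preimage of a cell under $g$ meets a number of cells which is at most a universal multiple of
\[\max(1,c/b_1)\max(1,c/b_2)\leq\frac{\|g\|^2}{b_1b_2}\leq\|g\|^3.\]
This bounds the last conditional entropy. As $r\to0$, the conditional probabilities of $a$ given $\mathcal Q(x)$ converge in $L^2$ to those given $x$, so $H(a\mid\mathcal Q(x))\to H(a\mid x)$.
\end{proof}

\begin{prop}\label{key}
If $(p,q,h)$ is attainable, with $p,q>0$ and $h>2p+q$, then $(0,q,h-p)$ is attainable.
\end{prop}
\begin{proof}
Put $\kappa=2p+q$. Fix a small $\varepsilon>0$ and take $L,S,U$ from Lemma~\ref{schottky}. The constants in $O(\varepsilon)$ below depend only on $p,q,h$.

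\smallskip
\emph{Step 1: two histories of one point.} Choose an ergodic stationary probability measure $\mu$ on $U$ for the uniform distribution on $S$. Running the random walk backwards gives points $x_0,x_1,\ldots\in U$ and letters $a_1,a_2,\ldots\in S$ with $x_{j-1}=a_jx_j$. For each $k$, the variables $a_1,\dots,a_k,x_k$ are independent, the letters are uniform, and $x_k$ has law $\mu$. This is a stationary ergodic Markov chain, in which $a_j$ is drawn from its conditional law given $x_{j-1}$. By Lemma~\ref{entropy},
\[H(a_1\mid x_0)\geq(h-\kappa-O(\varepsilon))L>0.\]
Let $(a_j',x_j')$ be a second copy of the chain with $x_0'=x_0$, conditionally independent of the first given $x_0$. Put $\gamma_n=a_1\cdots a_n$, and $\gamma'=a_1'\cdots a_m'$ for a large integer $m$.

Since the conditional entropy is positive, $a_1\neq a_1'$ with some probability $\delta>0$. Write $\pi(u\mid x_0)$ for the conditional probability that the chain begins with the word $u$. By the Markov property and Birkhoff's theorem, $-\frac1m\log\pi(\gamma'\mid x_0)$ tends to $H(a_1\mid x_0)$ almost surely. Hence, for large $m$, the event
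\begin{equation}\label{event}
a_1\neq a_1'\quad\text{and}\quad\pi(\gamma'\mid x_0)\leq e^{-(h-\kappa-O(\varepsilon))mL}
\end{equation}
has probability at least $\delta/2$.

\smallskip
\emph{Step 2: an element with $s$ small.} Fix $k\in\SO(3)$ whose first column represents $x_0$. Since $\gamma_nx_n=x_0=\gamma'x_m'$, we can write
\[\gamma_n=k\begin{pmatrix}c_n&0\\0&A_n\end{pmatrix}u_n,\qquad\gamma'=k\begin{pmatrix}c'&0\\0&A'\end{pmatrix}u'.\]
Here $c_n=|\gamma_nx_n|$, and $A_n$ is the matrix in orthonormal bases of the induced map $\R^3/x_n\to\R^3/x_0$. The factor $u_n$ is the product of a matrix $\left(\begin{smallmatrix}1&v\\0&I\end{smallmatrix}\right)$ with $|v|\leq\|\gamma_n\|/c_n$ and a rotation. Thus $\|u_n^{\pm1}\|\leq2e^{\varepsilon nL}$. The same description applies to $\gamma'$, and
\begin{equation}\label{block}
\gamma'^{-1}\gamma_n=u'^{-1}\begin{pmatrix}c_n/c'&0\\0&A'^{-1}A_n\end{pmatrix}u_n.
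\end{equation}
Put $\rho_n=\log(c_n/c')-\log\|A'^{-1}A_n\|$. We have $\rho_0<0$, because $c'>1$ and $|\det A'^{-1}|=c'$. The increments of $\rho_n$ are $O_S(1)$. Using $c_n\|A_n\|\leq\|\gamma_n^{-1}\|$ and $c'\|A'^{-1}\|\leq\|\gamma'\|\|\gamma'^{-1}\|$, we get
\begin{align*}
\rho_n&\geq2\log c_n-\log\|\gamma_n^{-1}\|-s(\gamma')-t(\gamma')\\
&\geq s(\gamma_n)-2\varepsilon nL-s(\gamma')-t(\gamma')\geq(p-3\varepsilon)nL-(p+q+2\varepsilon)mL.
\end{align*}
Let $n$ be the first index with $\rho_n\geq0$. Then $1\leq n\leq(1+q/p+O(\varepsilon))m$ and $\rho_n=O_S(1)$. The middle matrix in \eqref{block} has norm $c_n/c'$, and its value of $s$ is $\rho_n$. By \eqref{norms}, for large $m$,
\begin{equation}\label{wall}
s(\gamma'^{-1}\gamma_n)=O(\varepsilon)mL,\qquad t(\gamma'^{-1}\gamma_n)=(n-m)\kappa L+O(\varepsilon)mL.
\end{equation}

\smallskip
\emph{Step 3: counting.} Fix two words, of lengths $m$ and $n$. By conditional independence, the probability that \eqref{event} holds and that $\gamma'$ and $\gamma_n$ are these words is at most
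\[e^{-(h-\kappa-O(\varepsilon))mL}(\#S)^{-n}.\]
The index found in Step 2 takes $O(m)$ values. So, for one of them, the number of pairs of words with different first letters that satisfy \eqref{wall} is at least
\[\exp\big(nhL+m(h-\kappa)L-O(\varepsilon)mL\big).\]
By property (b) of an alphabet, we lose only a factor $O_S(m)$ in passing from these pairs to the elements $\gamma'^{-1}\gamma_n$. We lose another such factor in fixing their word length.

Now let $\varepsilon\to0$, with $m$ large in terms of $\varepsilon$ and $S$, and pass to a subsequence along which $n/m\to r\leq1+q/p$. We find that $r\geq1$ and that
\[\big(0,\ (r-1)\kappa,\ (r+1)h-\kappa\big)\]
is attainable. Its last entry is positive, so $r>1$ by \eqref{volume}. Finally,
\[\frac{(r+1)h-\kappa}{(r-1)\kappa}=\frac h\kappa+\frac{2h-\kappa}{(r-1)\kappa}\geq\frac h\kappa+\frac{(2h-\kappa)p}{q\kappa}=\frac{h-p}{q}.\qedhere\]
\end{proof}

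\begin{proof}[Proof of Theorem \ref{1.3}]
Suppose that $(0,1,h)$ is attainable for some $h>1$. By closedness and \eqref{volume}, there is a largest such $h$. By symmetry and Lemma~\ref{sum}, the triple $(p,1,(1+p)h)$ is attainable for every $p>0$. For small $p$ we have $(1+p)h>2p+1$. Proposition~\ref{key} then shows that $(0,1,h+(h-1)p)$ is attainable, contradicting maximality.

It follows that every attainable triple satisfies
\begin{equation}\label{bound}
h\leq2p+q.
\end{equation}
Indeed, this is \eqref{volume} if $q=0$, it was just proved if $p=0<q$, and Proposition~\ref{key} reduces the remaining case to that one.

Suppose now that the sums in the theorem are unbounded. Then there is a convergent sequence $(E_j)$ with $\sum_{\gamma\in E_j}\|\gamma\|^{-3}\to\infty$. Lemma~\ref{alphabet} gives an alphabet $S$ with $\sum_{a\in S}\|a\|^{-3}\geq e$. The words of length $k$ are distinct elements, and by submultiplicativity the sum of $\|\gamma\|^{-3}$ over them is at least $e^k$. Sort them by word length in $\Gamma$ and by the integer parts of $s$ and $t$. There are $O(k^3)$ classes. Taking the class that contributes most, and letting $k\to\infty$ along a subsequence, we obtain an attainable triple $(p,q,2p+q+1)$. This contradicts \eqref{bound}.
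\end{proof}

\section{Ergodicity}\label{sec:erg}

Theorem~\ref{1.3} allows the series $\sum_\gamma\|\gamma\|^{-3}$ to diverge. To handle this critical case we adapt the shadow arguments of Patterson--Sullivan theory \cite{Sul79,Coo93}. Put
\[\lambda_N=\frac1N\sum_{|\gamma|\leq N}w(\gamma)\,\delta_\gamma.\]
Word spheres are invariant under inversion, so each has mass $O(1/N)$ by Theorem~\ref{1.3}. In particular, the total masses are bounded. Call $A\subset\Gamma$ \emph{negligible} if $\lambda_N(A)\to0$. Fix $b\in\Gamma$ as in Fact~\ref{generic}(2).

\begin{lemma}\label{ties}
For every $K>0$ there is $C$ such that $\#\{k\in\Z:t(gb^kg')\leq K\}\leq C$ for all $g,g'\in G$.
\end{lemma}
\begin{proof}
We have $(gb^kg')^{-1}=\mu_1^kP_1+\mu_2^kP_2+\mu_3^kP_3$, where the $\mu_i$ are the eigenvalues of $b^{-1}$ and the $P_i$ are matrices of rank one, independent of $k$. The $|\mu_i|$ are distinct. So, apart from a number of values of $k$ bounded in terms of $b$ and $K$, one term has norm at least $10e^K$ times that of each other term. The ratio of the two largest singular values of the sum then exceeds $e^K$.
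\end{proof}

\begin{prop}\label{regular}
For every $K$, the sets $\{\gamma:s(\gamma)\leq K\}$ and $\{\gamma:t(\gamma)\leq K\}$ are negligible.
\end{prop}
\begin{proof}
On the first set, $w(\gamma)/w(\gamma^{-1})=e^{s(\gamma)-t(\gamma)}$ tends to $0$ by discreteness. So that set is negligible by Theorem~\ref{1.3}.

Let $A$ be the second set, and suppose that it is not negligible. Along a subsequence, $\lambda_N\to\lambda$ and $\lambda_N|_A\to\lambda'\neq0$ weakly on $\overline\Gamma$. Both limits are carried by $\partial\Gamma$. Since $w(g\gamma)\geq w(g)w(\gamma)$, we have
\begin{equation}\label{quasi}
w(g)\,g_*\lambda\leq\lambda\qquad(g\in\Gamma).
\end{equation}
Thus $\lambda$ is quasi-invariant, and its support is not a point. Choose $c>0$ such that the complement of any set of diameter at most $c$ has $\lambda$-measure at least $c$.

For each $k\geq0$, choose $r_k>0$ so that $b^{-k}$ maps all balls of radius $r_k$ in $\overline\Gamma$ to sets of diameter at most $c$. Put
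\[V_{\gamma,k}=\{\xi\in\partial\Gamma:d_\infty(b^k\xi,\gamma^{-1})\geq r_k\}.\]
Then $\lambda(V_{\gamma,k})\geq c$, and $\gamma b^kV_{\gamma,k}\subset\Sh_{R_k}(\gamma)$ for some $R_k$ by Fact~\ref{hyp}(4). Define
\[\lambda'_{N,k}=\frac1N\sum_{\gamma\in A,\ |\gamma|\leq N}w(\gamma)\frac{(\gamma b^k)_*(\lambda|_{V_{\gamma,k}})}{\lambda(V_{\gamma,k})},\qquad\Psi_N=\frac1N\sum_{\gamma\in A,\ |\gamma|\leq N}\mathbf 1_{\Sh_{R_0}(\gamma)}.\]
By Fact~\ref{hyp}(3) and \eqref{quasi}, for each $k$ we have $\lambda'_{N,k}\to\lambda'$ weakly and $\lambda'_{N,k}\leq C_k\lambda$ for some constant $C_k$. Because of this domination, the convergence holds against every bounded Borel function.

The functions $\Psi_N$ are uniformly bounded, so we may assume that they converge weak-$*$ in $L^\infty(\lambda)$ to some $\Psi\geq0$. By \eqref{quasi} we have $\lambda'_{N,0}\leq c^{-1}\Psi_N\lambda$. Hence $\lambda'\leq c^{-1}\Psi\lambda$, and therefore $\int\Psi\,d\lambda'>0$.

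Fix $\gamma\in\Gamma$ and $M\geq1$, and take $R'$ from Fact~\ref{hyp}(5) for $R=R_0$. For $0\leq k<M$ we have, uniformly in $\xi$,
\[\Psi_N(\gamma b^k\xi)\leq\frac1N\#\{g\in\Gamma:|g|\leq2N,\ \xi\in\Sh_{R'}(g),\ \gamma b^kg\in A\}+o(1).\]
Sum over $k$. By Lemma~\ref{ties}, each $g$ is counted a bounded number of times. By Fact~\ref{hyp}(3), only $O(N)$ elements $g$ occur. Since $\lambda$ is quasi-invariant, we may pass to the weak-$*$ limit and obtain
\[\sum_{k=0}^{M-1}\Psi(\gamma b^k\xi)\leq C\quad\text{for $\lambda$-almost every }\xi,\]
where $C$ is independent of $\gamma$ and $M$. It follows that
\[\sum_{k=0}^{M-1}\int\Psi\,d\lambda'_{N,k}\leq c^{-1}C\,\lambda(\partial\Gamma)\,\lambda_N(\Gamma).\]
Letting $N\to\infty$, we see that $M\int\Psi\,d\lambda'$ is bounded independently of $M$. This is a contradiction.
\end{proof}

Let $\Gamma$ act diagonally on $S^2\times D\times\overline\Gamma$ and on $S^2\times D$. On either space, write $\iota$ for the antipodal map of the first factor. Call a finite signed measure $\nu$ \emph{conformal} if $g_*(J_g\nu)=\nu$ for all $g\in\Gamma$. A positive conformal measure satisfies $w(g)\,g_*\nu\leq\nu$.

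From now on, $N\to\infty$ along a subsequence for which the weak limit
\[\nu^+=\lim\frac1N\sum_{|\gamma|\leq N}w(\gamma)\,\delta_{(\alpha_\gamma,\,\gamma o,\,\gamma)}\]
exists. Put $\nu=\nu^++\iota_*\nu^+$, which may be zero. We shall use the following condition.
\begin{equation}\tag{$*$}\label{star}
\text{No nonempty $\Gamma$-invariant subset of $S^2$ lies in a closed hemisphere.}
\end{equation}

\begin{prop}\label{ergodic}
The measure $\nu$ is conformal. If \eqref{star} holds, then every $\Gamma$-invariant Borel set is null or conull for $\nu$.
\end{prop}
\begin{proof}
Put $u_\gamma=l_\gamma^Te_3$ and $v_\gamma=l_\gamma^Te_1$. Then
\begin{equation}\label{rankone}
\gamma^{-T}/\|\gamma^{-1}\|=\alpha_\gamma u_\gamma^T+O(e^{-t(\gamma)}),\qquad\gamma/\|\gamma\|=(k_\gamma e_1)v_\gamma^T+O(e^{-s(\gamma)}).
\end{equation}
Fix $g\in\Gamma$. When $t(\gamma)$ is large, $w(g\gamma)/w(\gamma)$ is close to $J_g(\alpha_\gamma)$, and $\alpha_{g\gamma}$ is close to $\pm g\cdot\alpha_\gamma$. By Proposition~\ref{regular}, $\nu$ is therefore conformal. The same proposition shows that $\nu$ is carried by $S^2\times\RP^2\times\partial\Gamma$, where $z\in\RP^2$ is identified with $zz^T\in D$.

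Assume \eqref{star}. Let $A$ be an invariant set of positive measure, and put $\nu_A=\nu|_A$. For $(u,v,\eta)\in S^2\times S^2\times\overline\Gamma$ and $r\geq0$, let
\[V_r(u,v,\eta)=\{(\alpha,z,\xi)\in S^2\times\RP^2\times\partial\Gamma:\langle\alpha,u\rangle>r,\ |\langle z,v\rangle|>r,\ d_\infty(\xi,\eta)>r\}.\]
We claim that $V_0(u,v,\eta)$ always meets $\supp\nu_A$. Let $Y$ be a minimal nonempty closed invariant subset of this support. By \eqref{star}, the open subset $Y'=Y\cap\{\langle\alpha,u\rangle>0\}$ of $Y$ is nonempty. So finitely many translates $g_i^{-1}Y'$ cover $Y$. Fix $(\alpha,z,\xi)\in Y$. If the claim failed, every $\gamma\in\Gamma$ would satisfy $\langle g_i\gamma z,v\rangle=0$ or $g_i\gamma\xi=\eta$ for some $i$. This contradicts Fact~\ref{generic}(1).

By the claim and compactness, there is $r>0$ with $\nu_A(V_r(u,v,\eta))\geq r$ for all $(u,v,\eta)$. Put $V_\gamma=V_r(u_\gamma,v_\gamma,\gamma^{-1})$, and consider
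\[\frac1N\sum_{|\gamma|\leq N}w(\gamma)\frac{\gamma_*(\nu_A|_{V_\gamma})}{\nu_A(V_\gamma)}.\]
The measure $\nu_A$ is conformal, and the last coordinate of $\gamma V_\gamma$ lies in $\Sh_R(\gamma)$ for a fixed $R$. By Fact~\ref{hyp}(3), these measures are at most $C\nu_A$ for some $C$. By \eqref{rankone}, the set $\gamma V_\gamma$ lies in a small neighborhood of $(\alpha_\gamma,\gamma o,\gamma)$ when $s(\gamma)$ and $t(\gamma)$ are large. So these measures converge to $\nu^+$, by Proposition~\ref{regular}. Thus $\nu^+$ is carried by $A$. If the complement of $A$ also had positive measure, it would carry $\nu^+$ as well, and $\nu$ would be zero.
\end{proof}

\section{Flux at infinity}\label{sec:flux}

In this section we assume \eqref{star}. Let $\theta$ be a smooth closed $\Gamma$-invariant $2$-form on $X$ whose support is compact modulo $\Gamma$. Choose a nonnegative $\varrho\in C_c^\infty(X)$ whose $\Gamma$-translates sum to $1$ near $\supp\theta$, and choose $R$ with $\supp\varrho\subset B(o,R)$. Put $B_\gamma=B(\gamma o,R)$ and
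\[\chi_N(y)=\sum_{|\gamma|\leq N}\Big(1-\frac{|\gamma|}N\Big)\varrho(\gamma^{-1}y).\]
On $\supp\theta$ we have $0\leq\chi_N\leq1$, $\chi_N\to1$ pointwise, $|d\chi_N|=O(1/N)$, and $|\chi_N\circ g-\chi_N|\leq|g|/N$ for $g\in\Gamma$. Define a signed measure $T_N$ on $S^2\times D$ by
\[T_N(f)=\int_{S^2}\Big(\int_{I+C_\alpha}f(\alpha,\cdot)\,d\chi_N\wedge\theta\Big)d\alpha.\]

\begin{prop}\label{flux}
Along the chosen subsequence, $T_N\to0$ weakly.
\end{prop}
\begin{proof}
By Lemma~\ref{geometry}(1) and (4), the ball $B_\gamma$ contributes $O(w(\gamma)/N)$ to the total variation of $T_N$, and the balls with $|\gamma|\leq N$ account for all of it. So the total variations are bounded. Let $T$ be a weak limit point. When $s(\gamma)$ and $t(\gamma)$ are large, the contribution of $B_\gamma$ lies near $(\pm\alpha_\gamma,\gamma o)$, by Lemma~\ref{geometry}(1) and (5). Proposition~\ref{regular} gives $|T|\leq C\bar\nu$, where $\bar\nu$ is the projection of $\nu$ to $S^2\times D$. Moreover $\iota_*T=-T$, since $C_\alpha$ and $C_{-\alpha}$ have opposite orientations.

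We show that $T$ is conformal. Let $f$ be smooth, let $g\in\Gamma$, and put $x=gg^T$. Since $\theta$ is invariant, a change of variables gives
\[T_N\big((f\circ g)J_g\big)=\int_{S^2}\Big(\int_{x+C_\alpha}f\,d(\chi_N\circ g^{-1})\wedge\theta\Big)d\alpha.\]
We must replace $\chi_N\circ g^{-1}$ by $\chi_N$, and $x$ by $I$. Below, $df$ denotes the differential with $\alpha$ fixed. For $\psi=\chi_N\circ g^{-1}-\chi_N$, Stokes' theorem gives
\begin{equation}\label{stokes1}
\int_{x+C_\alpha}f\,d\psi\wedge\theta=\int_{x+\partial C_\alpha}f\psi\,\theta-\int_{x+C_\alpha}\psi\,df\wedge\theta.
\end{equation}
Suppose that $x\neq I$. Almost every $\alpha$ is not an eigenvector of $x$, and then $I$ and $x$ are linearly independent modulo the span of $C_\alpha$. In that case $[I,x]+C_\alpha$ embeds properly in $X$ as a convex set of dimension $4$. With suitable orientations,
\begin{equation}\label{stokes2}
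\Big(\int_{x+C_\alpha}-\int_{I+C_\alpha}\Big)f\,d\chi_N\wedge\theta=\int_{[I,x]+\partial C_\alpha}f\,d\chi_N\wedge\theta+\int_{[I,x]+C_\alpha}df\wedge d\chi_N\wedge\theta.
\end{equation}
Apply Lemma~\ref{geometry} with $\mathcal K=[I,x]$ to the right-hand sides of \eqref{stokes1} and \eqref{stokes2}. In each, the ball $B_\gamma$ contributes $O(1/N)$ to the first term, and only if $t(\gamma)\leq C$. It contributes $O(e^{-s(\gamma)}/N)$ to the second term. It contributes nothing unless $\alpha$ lies in a set of area $O(w(\gamma))$. After integration in $\alpha$, the total error is at most a constant times
\[\frac1N\sum_{|\gamma|\leq N+|g|}w(\gamma)\big(\mathbf 1_{t(\gamma)\leq C}+e^{-s(\gamma)}\big),\]
which tends to zero by Proposition~\ref{regular}. Hence $T$ is conformal.

The density $dT/d\bar\nu$ is therefore $\Gamma$-invariant, and it is constant by Proposition~\ref{ergodic}. Since $\iota_*\bar\nu=\bar\nu$ and $\iota_*T=-T$, we conclude that $T=0$.
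\end{proof}

Call a pair $(z,z')$ \emph{generic} if, for every compact $\mathcal K\subset\mathcal P$ and every $R'$, the set $\bigcup_{x\in\mathcal K}\Delta_x(z,z')$ meets only finitely many of the balls $B(\gamma o,R')$. Since $\Phi(o)<\infty$, almost every pair is generic, by Lemma~\ref{geometry}(3) and the Borel--Cantelli lemma. For a generic pair,
\[F_x(z,z')=\int_{\Delta_x(z,z')}\theta\]
is a smooth function of $x\in X$. It is antisymmetric in $(z,z')$ and even in each of $z$ and $z'$. Informally, the sum in the next proposition is the integral of $\theta$ over the maximal flat with vertices $z,z',z''$.

\begin{prop}\label{cocycle}
For almost every $(z,z',z'')$, we have $F_I(z,z')+F_I(z',z'')+F_I(z'',z)=0$.
\end{prop}

The proof uses Funk's hemispherical transform $\mathcal Hf(\alpha)=\int_{\langle v,\alpha\rangle>0}f(v)\,dv$ on $S^2$.

\begin{fact}[\cite{Rub99}]\label{funk}
The symmetric operator $\mathcal H$ maps the space of smooth odd functions on $S^2$ bijectively to itself.
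\end{fact}

Indeed, on spherical harmonics of odd degree $l$ it acts by $2\pi\int_0^1P_l$, where $P_l$ is the Legendre polynomial, and the absolute value of this number is comparable to $l^{-3/2}$.

\begin{proof}[Proof of Proposition \ref{cocycle}]
\emph{Step 1: $F_I$ is a limit of line integrals.} Put $F^N(z,z')=\int_{\Delta_I(z,z')}\chi_N\theta$. By Lemma~\ref{geometry}(3) and (4), the function $(z,z')\mapsto\int_{\Delta_I(z,z')}|\theta|$ is integrable. So $F^N\to F_I$ in $L^1(S^2\times S^2)$.

Pull back $\chi_N\theta$ by the map $(\tau,v)\mapsto I+\tau vv^T$ on $[0,\infty)\times S^2$, contract with $\partial_\tau$, and integrate in $\tau$. This gives a smooth $1$-form $\omega_N$ on $S^2$, invariant under the antipodal map. For $z\neq\pm z'$, put $\alpha=z\times z'/|z\times z'|$ and
\[W(z,z')=\{\tau zz^T+\tau'z'z'^T+\sigma(zz'^T+z'z^T):\tau,\tau'\geq0,\ 0\leq\sigma\leq\sqrt{\tau\tau'}\}\subset C_\alpha.\]
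The boundary of $I+W(z,z')$ consists of $\Delta_I(z,z')$ and the points $I+\tau vv^T$ with $v$ on the shorter arc $[z,z']$. By Stokes' theorem, with a fixed sign,
\[F^N(z,z')-\int_{[z,z']}\omega_N=\pm\int_{I+W(z,z')}d\chi_N\wedge\theta.\]

Integrate this against a smooth function $\zeta$ with compact support in $\{z\neq\pm z'\}$. Write $dz\,dz'=dm_\alpha\,d\alpha$, where $(m_\alpha)$ is an $\SO(3)$-equivariant family of absolutely continuous measures on the pairs of unit vectors in $\alpha^\perp$. The right-hand side becomes the integral defining $\pm T_N$, with $f(\alpha,I+A)$ replaced by
\[\zeta^\sharp(\alpha,A)=\int_{\{(z,z'):A\in W(z,z')\}}\zeta\,dm_\alpha\qquad(0\neq A\in C_\alpha).\]
This function depends only on $\alpha$ and $A/\tr A$. It is continuous, because the coordinate $\sigma$ of a given $A\neq0$ vanishes only for an $m_\alpha$-null set of pairs. Extend it continuously to $S^2\times D$. The images of $A$ and $I+A$ in $D$ become close as $A\to\infty$, and a bounded part of $X$ contributes $O(1/N)$. So the integral is $\pm T_N(\zeta^\sharp)+o(1)$, which tends to zero by Proposition~\ref{flux}. We have shown that
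\begin{equation}\label{lines}
\int_{[z,z']}\omega_N\longrightarrow F_I(z,z')\quad\text{as distributions on }\{z\neq\pm z'\}.
\end{equation}

\emph{Step 2: $d\omega_N$ tends to zero.} Write $d\omega_N=f_N\,dv$. The function $f_N$ is odd, since the antipodal map reverses orientation. The arcs $[z,z']$ and $[z',-z]$ form half of the great circle with pole $\alpha$. Hence
\[\int_{[z,z']}\omega_N+\int_{[z',-z]}\omega_N=\tfrac12\mathcal Hf_N(\alpha).\]
By \eqref{lines}, the left-hand side converges to $F_I(z,z')+F_I(z',-z)=0$. Testing against the product of a smooth function of $\alpha$ and a bump function of $\langle z,z'\rangle$, we see that $\mathcal Hf_N\to0$ as distributions on $S^2$. By Fact~\ref{funk}, $f_N\to0$ as distributions.

\smallskip
\emph{Step 3: triangles.} Let $\zeta$ now be a smooth function with compact support in the set of linearly independent triples $(z,z',z'')$. For $v\in S^2$, let $\hat\zeta(v)$ be the integral of $\zeta\cdot\operatorname{sign}\det(z,z',z'')$ over the triples whose spherical triangle contains $v$. For $k\in\SO(3)$, the value $\hat\zeta(ke_1)$ is obtained by integrating the rotated function $\zeta\circ k$ over a fixed set, so $\hat\zeta$ is smooth. By \eqref{lines} and Stokes' theorem on spherical triangles,
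\[\int\zeta\cdot\big(F_I(z,z')+F_I(z',z'')+F_I(z'',z)\big)=\lim\int_{S^2}\hat\zeta f_N\,dv=0.\qedhere\]
\end{proof}

\section{Vanishing}\label{sec:van}

We now construct invariant primitives and prove Theorems~\ref{1.2} and~\ref{1.1}.

\begin{prop}\label{primitive}
Assume \eqref{star}. Let $\theta$ be a smooth closed form of degree $1$ or $2$ on $\Gamma\backslash X$ with compact support. Then $\theta=d\beta$ for a current $\beta$ on $\Gamma\backslash X$ supported in $\{\Phi\geq c\}$, for some $c>0$.
\end{prop}
\begin{proof}
Lift $\theta$ to $X$, and suppose first that it has degree $2$. If $z\in\RP^2$ belongs to a generic pair, define a $1$-form on $\mathcal P$ by
\[(\beta_z)_x(Y)=\int_0^\infty\theta_{x+\tau zz^T}(Y,zz^T)\,d\tau.\]
The integrand has compact support, locally uniformly in $x$. The form $\beta_z$ is invariant under scaling and vanishes on the radial direction, so it descends to $X$. Since $\theta$ is closed, differentiation under the integral sign gives
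\[d\beta_z=\theta,\qquad d_xF_x(z,z')=\beta_z-\beta_{z'}.\]
The second identity shows that $F_x(z,z')+F_x(z',z'')+F_x(z'',z)$ does not depend on $x$. By Proposition~\ref{cocycle}, for almost every triple it vanishes for all $x$.

For $x=go$, let $m_x$ be the image under $g$ of the uniform probability measure on $\RP^2$. These measures are equivalent, with locally bounded densities. For almost every $z$, let $u_z(x)$ be the lower median of $F_x(z,\cdot)$ for $m_x$:
\[u_z(x)=\inf\big\{a\in\R:m_x\{z':F_x(z,z')\leq a\}\geq\tfrac12\big\}.\]
This is a Borel function on $X$. It is locally bounded, because the supremum of $|F_x(z,z')|$ over a compact set of points $x$ is finite for almost every $z'$. Adding a constant to a function adds that constant to its median, so $u_z(x)-u_{z''}(x)=F_x(z,z'')$ for almost every $(z,z'')$. Hence the current
\[\beta=\beta_z-du_z\]
is the same for almost every $z$, and $d\beta=\theta$. The construction is equivariant and $\Gamma$ preserves null sets, so $\beta$ is $\Gamma$-invariant.

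Fix $x_0=go$. Call $(z,z')$ bad if $\Delta_x(z,z')$ meets $\supp\theta$ for some $x\in B(x_0,1)$. Translating by $g^{-1}$ and applying Lemma~\ref{geometry}(3), we see that the bad pairs have $m_{x_0}\otimes m_{x_0}$-measure at most $C\Phi(x_0)$, with $C$ independent of $x_0$. Suppose that $C\Phi(x_0)<1/4$. Then there is a set of $z$ of positive measure for which the $z'$ with $(z,z')$ bad have measure less than $1/2$. For such $z$, both $\beta_z$ and $u_z$ vanish on $B(x_0,1)$. So $\beta$ vanishes there, and we may take $c=1/(4C)$.

If $\theta$ has degree $1$, put $\beta_z(x)=-\int_0^\infty\theta_{x+\tau zz^T}(zz^T)\,d\tau$. Then $d\beta_z=\theta$, and Stokes' theorem on $\Delta_x(z,z')$ gives $\beta_z=\beta_{z'}$ for generic pairs. The common value $\beta$ is $\Gamma$-invariant, and the same argument bounds its support.
\end{proof}

\begin{proof}[Proof of Theorem \ref{1.2}]
Restriction to a subgroup of finite index is injective on real cohomology. By Selberg's lemma, we may assume that $\Gamma$ is torsion-free and lies in the identity component of its real Zariski closure. We may also assume that $\Gamma$ is not cyclic. It then has no nontrivial solvable normal subgroup.

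Suppose that $\Gamma$ is not Zariski-dense. If it acts irreducibly on $\R^3$, then it is conjugate into $\SO(2,1)$. Otherwise it lies in the identity component of a maximal parabolic subgroup, which is an extension of $\SL(2,\R)$ by a connected solvable group. The projection of $\Gamma$ to $\SL(2,\R)$ is injective. By Auslander's theorem \cite[Theorem~8.24]{Rag72}, the closure of its image has solvable identity component. The image meets this component in a dense subgroup of it, which is solvable and normal in the image, hence trivial. So the image is discrete. In both cases $\Gamma$ acts freely and properly on the hyperbolic plane, and the theorem follows.

Suppose that $\Gamma$ is Zariski-dense and that \eqref{star} fails. Then the dual representation preserves a closed convex cone different from $\{0\}$ and $\R^3$. By irreducibility, this cone has nonempty interior and contains no line. So $\Gamma$ acts freely and properly on a properly convex domain of $\RP^2$, by isometries of the Hilbert metric. The theorem follows again.

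In the remaining case, $\Gamma$ is Zariski-dense and \eqref{star} holds. The manifold $Y=\Gamma\backslash X$ is aspherical, oriented, noncompact and of dimension $5$. Thus only $k=3$ and $k=4$ need to be considered. Let $\eta$ be a closed $k$-form on $Y$.

We first make $\eta$ vanish on the thin part. By the Margulis lemma \cite{BGS85}, there is $\varepsilon>0$ such that the elements of $\Gamma$ moving a point $x\in X$ by less than $\varepsilon$ generate a virtually nilpotent group. Let $X_\varepsilon$ be the open set where this group is nontrivial. By Fact~\ref{hyp}(1), the group lies in a unique maximal cyclic subgroup, which is locally constant on $X_\varepsilon$. The stabilizer of a component of $X_\varepsilon$ normalizes this subgroup, so it is cyclic. Hence each component of $\Gamma\backslash X_\varepsilon$ lifts to a cover of $Y$ with cyclic fundamental group, and $\eta$ is exact on $\Gamma\backslash X_\varepsilon$. Multiply a primitive by a cutoff function and subtract its differential. We may thus assume that $\eta$ vanishes on $\Gamma\backslash X_{\varepsilon/2}$.

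Let $\theta$ be a closed $(5-k)$-form on $Y$ with compact support, and take $\beta$ from Proposition~\ref{primitive}. By Lemma~\ref{green}, the set $\supp\beta\cap\supp\eta$ is compact. Choose $\chi\in C_c^\infty(Y)$ equal to $1$ near this set and near $\supp\theta$. Then
\[\int_Y\theta\wedge\eta=\langle d\beta,\chi\eta\rangle=\pm\langle\beta,d\chi\wedge\eta\rangle=0.\]
By Poincar\'e duality, $\eta$ is exact. Hence $H^k(\Gamma;\R)=H^k(Y;\R)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{1.1}]
After passing to a double cover, we may assume that $M$ is orientable. The group $\pi_1(M)$ is Gromov hyperbolic, and $H^{\dim M}(\pi_1(M);\R)\neq0$ because $M$ is closed and aspherical. By Theorem~\ref{1.2}, it is not isomorphic to a discrete subgroup of $\SL(3,\R)$. In particular, it does not embed in $\SL(n,\Z)$ for $n\leq3$. For every $n\geq4$, the group $\SL(n,\Z)$ contains a closed hyperbolic $3$-manifold group, and even a Zariski-dense one, by \cite{ADLM25}.
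\end{proof}

\end{document}
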